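\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\renewcommand{\AA}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\pa}{\partial}

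\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Stability conditions over the K\"ahler moduli space]{Stability conditions over the stringy K\"ahler moduli space of a Calabi--Yau hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth anticanonical hypersurface in a smooth toric Fano variety. We prove that the periods of the mirror family are central charges of Bridgeland stability conditions on $X$ over the entire complement of the discriminant, and that the monodromy of this family is given by autoequivalences. The dimension and the number of K\"ahler parameters are arbitrary. The proof combines gluing with an a priori estimate for holomorphic families of stability conditions, which lets us run the heat equation on the square root stack along $X$.
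\end{abstract}

\maketitle

\section*{Introduction}

Stability conditions were invented to describe how B-branes on a Calabi--Yau manifold $X$ change with the K\"ahler parameters. These parameters form the \emph{stringy K\"ahler moduli space}, which is the base of the mirror family. The prediction of Douglas \cite{Doug}, as formulated by Bridgeland \cite{Br09}, is that this space maps to the space of stability conditions on $X$ modulo autoequivalences, with the periods of the mirror as central charges. The picture is understood for elliptic curves and K3 surfaces \cite{Br07,Br08} and in noncompact examples such as local $\P^2$ \cite{BM}. For compact $X$ of higher dimension even the existence of stability conditions was settled only recently \cite{Li,LL}. The recent constructions concern two special places in the moduli space: the large volume limit \cite{Li,LL,OAI2} and the Gepner point of a hypersurface in projective space \cite{OAI1,ALT}. The prediction itself is global. To prove it one has to show that the support property survives along every path avoiding the discriminant.

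We do this for all smooth anticanonical hypersurfaces $X$ in smooth toric Fano varieties $Y$. Let $W_t$, for $t\in H^2(Y,\C)$, be the Laurent polynomial mirror to $Y$. The mirror of $X$ is the hypersurface $W_t=1$, and the stringy K\"ahler moduli space is
$$\MM=\{t\ |\ \text{the hypersurface }W_t=1\text{ is smooth}\}/2\pi iH^2(Y,\Z).$$
Our main result, Theorem \ref{main-thm}, says that \emph{the period map lifts to a holomorphic map from the universal covering of $\MM$ to $\Stab(X)$, which is geometric near the large volume limit and descends to a map $\MM\to\Aut\DD(X)\backslash\Stab(X)$}. Examples are the bicubic in $\P^2\times\P^2$ and the tetraquadric in $(\P^1)^4$, where $\MM$ has dimension $2$ and $4$. We do not treat orbifold ambient spaces or complete intersections, and we do not discuss injectivity of the map.

The main tool is an interior estimate (Proposition \ref{interior-prop}). If the central charges of a holomorphic family of stability conditions satisfy a system of differential equations, then the speed at which phases and masses move is bounded in terms of the system alone. It follows that a family parametrized by a whole affine space can be evolved by equations such as the heat equation (Theorem \ref{flow-thm}).

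The family we want on $X$ has singularities, so we first embed $\DD(X)$ in a category carrying an entire family. This is the derived category of the square root stack of $Y$ along $X$, which is glued from $\DD(Y)$ and $\DD(X)$. Collins and Polishchuk \cite{CP} constructed stability conditions on such categories by gluing. They also found that the stability space of a single ramification point is uniformized by the error function. We use their family as the initial value for the heat equation. The solution has central charges $\int e^{-\la(W-u)^2}$, and as $\la\to\infty$ the Gaussian concentrates on $W=u$. We show that $\DD(X)$ then splits off again, now with the periods of this hypersurface as its central charge, for every regular value $u$.

Section \ref{glue-sec} collects the gluing constructions we need. The products constructed there are close to those of Liu \cite{Liu} and of Aravena, Liu and Tevelev \cite{ALT}. Gluing a subcategory of small mass is close to \cite{BPPW,HLR}, and the link between mutations and paths of stability conditions comes from \cite{HL} (see also \cite{KRZ}). In section \ref{fano-sec} we construct an auxiliary family on $Y$, using flat surfaces \cite{HKK} and homological mirror symmetry for $Y$. Mirror symmetry for $X$ is not used. Section \ref{root-sec} treats the root stack, and section \ref{cy-sec} contains the proof of the main theorem.

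\medskip
\noindent
{\it Notation.} We work over $\C$ and write $\DD(X)$ for the bounded derived category of coherent sheaves. In a semiorthogonal decomposition $\lan\DD_1,\DD_2\ran$ there are no morphisms from $\DD_2$ to $\DD_1$. The phase of $z\in\C^*$ is $\phi(z)=(\arg z)/\pi$. Once $\log z$ is chosen, $z\si$ is the stability condition obtained from $\si$ by multiplying the central charge by $z$ and adding $\phi(z)$ to the phases. We write $d$ for Bridgeland's distance between slicings, and $C$ for constants.

\section{Holomorphic families of stability conditions}

All our categories are smooth and proper dg categories $\DD$ with numerical Grothendieck group $\NN(\DD)$ of finite rank. Let $\si=(Z,P)$ be a numerical stability condition. The \emph{mass} $m_\si(E)$ is the sum of $|Z(A_j)|$ over the Harder--Narasimhan (HN) factors $A_j$ of $E$. It is subadditive in exact triangles \cite[Prop.~3.3]{Ik}. We denote by $\Stab(\DD)$ the set of $\si$ satisfying the \emph{mass-Hom bound} of \cite{HLR}: for every $G$ there is $C$ such that $\dim\Hom^*(G,E)\le Cm_\si(E)$ for all $E$. It suffices to check this for a generator $G$ and semistable $E$. The bound implies the support property and is preserved by deformations, so $\Stab(\DD)\to\Hom(\NN(\DD),\C)$ is a local isomorphism. Any dg functor between our categories is a summand of an iterated extension of functors $\operatorname{RHom}(G,-)\ot G'$. Hence it changes phases by a bounded amount and increases masses by at most a bounded factor.

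A \emph{lift} of a continuous family of central charges is a continuous map to $\Stab(\DD)$ with these central charges. Over a connected base it is determined by one value. A \emph{family} over a complex manifold is a lift of a holomorphic family of central charges. We will often use the following consequence of \cite[Prop.~4.2]{CP}:
\begin{equation}\label{coarse-eq}
Z_k\to Z\ \text{ and }\ \limsup d(\si_k,\si)<1\quad\Longrightarrow\quad\si_k\to\si.
\end{equation}
In particular, stability conditions with equal central charges at distance $<1$ coincide.

Put $\|U\|_\si=\sup|U(E)|/m_\si(E)$. If $\|Z'-Z\|_\si\le\eps<1/10$, the segment from $Z$ to $Z'$ lifts, and ends within distance $\eps$ of $\si$ \cite[Thm.~7.1]{Br07}. We call the endpoint a \emph{small deformation} of $\si$. More generally, say that a slicing $P$ is \emph{$\eps$-adapted} to $Z'$ if for all nonzero $E\in P(\phi)$ the phase of $Z'(E)$ is within $\eps$ of $\phi$, and $\dim\Hom^*(G,E)\le C|Z'(E)|$ for a generator $G$. For $\eps<1/10$ there is then a stability condition with central charge $Z'$ within distance $\eps$ of $P$. Indeed, the proof of \cite[Thm.~7.1]{Br07} uses only the condition on phases and the finite length of thin subcategories, and the latter holds because $|Z'(E)|$ is bounded below.

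Consider a smooth path in $\Stab(\DD)$. After a step of size $x$ the HN factors of a semistable object have phases within $O(x)$ of each other, so its mass is $(1+O(x^2))|Z|$. By subadditivity, the upper right derivative of the mass of any object satisfies
\begin{equation}\label{dini-eq}
D^+m(E)\le\sum_j|Z(A_j)|\cdot\Re\frac{Z'(A_j)}{Z(A_j)}.
\end{equation}
Thus, for a path from $\si_0$ to $\si_1$ of length $\ell=\int\|Z'\|$, we have
\begin{equation}\label{length-eq}
d(\si_0,\si_1)\le\ell,\qquad e^{-\ell}m_{\si_0}\le m_{\si_1}\le e^{\ell}m_{\si_0},\qquad\|Z_1-Z_0\|_{\si_0}\le e^\ell-1.
\end{equation}
A lift of a path can be continued as long as the masses stay above a fixed multiple of the initial ones.

The next lemma is a maximum principle. It says that an object moving at the greatest possible speed cannot decay appreciably.

\begin{lem}\label{persist-lem}
Let $\si^k$ be families, on arbitrary categories, over discs $|z|<R_k$ with $R_k\to\infty$. Assume that $\|\pa_zZ^k\|\le1+o(1)$ locally uniformly. Let $E_k$ be semistable at $z=0$, with $\pa_z\log Z^k(E_k)\to1$ there. Then, locally uniformly,
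$$Z^k_z(E_k)/Z^k_0(E_k)\to e^z,\qquad m_z(E_k)/|Z^k_z(E_k)|\to1.$$
\end{lem}

\begin{proof}
The functions $f_k=Z^k_z(E_k)/Z^k_0(E_k)$ are locally bounded by \eqref{length-eq}, so we may assume that $f_k\to f$, where $f(0)=f'(0)=1$. Consider a segment starting at $0$ on which $f\ne0$ and $\Re(f'/f)\ge1$. At a point of this segment let $A_j$ be the HN factors of $E_k$, and set
$$p_j=\frac{|Z(A_j)|}{m(E_k)},\qquad q_j=\frac{Z(A_j)}{Z(E_k)},\qquad h_j=\frac{Z'(A_j)}{Z(A_j)},\qquad g=\log\frac{m(E_k)}{|Z(E_k)|},$$
$$\eta^2=\sum_j|q_j-p_j|^2/p_j=e^{2g}-1,\qquad v^2=\sum_jp_j|h_j-1|^2.$$
We have $\sum q_jh_j=f_k'/f_k$, and by the Cauchy--Schwarz inequality this differs from $\sum p_jh_j$ by at most $\eta v$. Since $|h_j|\le1+o(1)$,
$$v^2\le2\sum_jp_j\Re(1-h_j)+o(1)\le2\eta v+o(1),$$
so $v\le2\eta+o(1)$. The function $g$ is bounded on the segment, and \eqref{dini-eq} gives $D^+g\le\eta v\le Cg+o(1)$. As $g(0)=0$, Gronwall's lemma shows that $g\to0$. Hence $v\to0$, and $f'/f=1$ on the segment.

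If $f'/f$ were not constant, there would be such a segment with $\Re(f'/f)>1$ away from $0$. Therefore $f=e^z$, and the argument applies to every segment.
\end{proof}

\begin{definition}
Let $Z$ be a holomorphic family of central charges over an open subset of $\C^M$, and fix $r\ge1$. For $v\in\NN(\DD)$ put $J_\rho(v)=\sum_{|\beta|<r}\rho^{-|\beta|}|\pa^\beta Z(v)|$. We say that $Z$ is \emph{$(r,\rho)$-tame} at a point if $|\pa^\alpha Z(v)|\le\rho^rJ_\rho(v)$ there for all $v$ and all $|\alpha|=r$.
\end{definition}

Note that this property is preserved when $\rho$ is increased.

\begin{prop}\label{interior-prop}
If a family over a ball of radius $1/\rho$ in $\C^M$ is $(r,\rho)$-tame, then $\|\pa^\beta Z\|\le C\rho^{|\beta|}$ at the center, where $C$ depends only on $r$, $M$ and $\beta$.
\end{prop}

\begin{proof}
We may assume that the ball is $|z|<1$. We use Zalcman's rescaling argument \cite{Zal} to bound $(1/2-|z|)\|dZ\|$ on $|z|\le1/2$. If there is no bound, choose a sequence of families for which the maximum tends to infinity. Let it be attained at $z_k$, and pass to the coordinate $w=\|dZ(z_k)\|(z-z_k)$. In this coordinate $\|dZ\|\le1+o(1)$ on compact sets, and $\|dZ\|=1$ at the origin. Choose semistable objects $E_k$ asymptotically realizing the latter norm. By \eqref{length-eq}, a subsequence of $Z_w(E_k)/Z_0(E_k)$ converges to an entire function. Its derivatives of order $r$ vanish by tameness, so it is a polynomial. But by Lemma \ref{persist-lem} its restriction to some line is an exponential, a contradiction.

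Thus $\|dZ\|\le C$ for $|z|\le1/4$. By \eqref{length-eq} we get $|Z_z(E)|\le Cm_0(E)$ on this ball, and Cauchy's estimates finish the proof.
\end{proof}

\begin{cor}\label{normal-cor}
Let $\si^k$ be families over a domain $U\subset\C^M$, with $Z^k\to Z$ locally uniformly and $\si^k(z_0)\to\si_0$. Assume that all $Z^k$ factor through a quotient $\Lambda$ of $\NN(\DD)\ot\C$ such that $Z(v)\not\equiv0$ for all nonzero $v\in\Lambda$. Then $\si^k$ converges to a family over $U$.
\end{cor}

\begin{proof}
Near any point, finitely many derivatives of $Z$ span $\Lambda^*$. Hence, for large $k$, the $Z^k$ are locally $(r,\rho)$-tame with $r$ and $\rho$ independent of $k$. By Proposition \ref{interior-prop} the class of $E$ in $\Lambda$ has norm at most $Cm_{\si^k}(E)$. So $\|Z-Z^k\|_{\si^k}\to0$ on compact sets. The small deformations of $\si^k$ with central charge $Z$ pass through $\si_0$, so they fit together.
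\end{proof}

\begin{prop}\label{removable-prop}
A family over a punctured disc extends to the disc if its central charge extends holomorphically.
\end{prop}

\begin{proof}
The span of the functions $Z(v)$ has a basis $z^{n_j}(1+O(z))$ with distinct $n_j$. So in the coordinate $s=\log z$ it is the solution space of a monic equation with bounded coefficients. By Proposition \ref{interior-prop}, the number $c=\limsup_{z\to0}\|\pa_sZ\|$ is finite. Suppose that $c=0$. Then \eqref{length-eq} bounds the constant in the support property by $C|z|^{-1/2}$, so a single $\si_z$ has small deformations with all the central charges $Z_{z'}$, $|z'|\le|z|$. This gives the extension.

Suppose that $c>0$. Lemma \ref{persist-lem} gives points $s_k$, objects $E_k$ semistable at $s_k$, and $h$ with $|h|=c$, such that $Z_{s_k+s}(E_k)/Z_{s_k}(E_k)\to e^{hs}$ and $m(E_k)/|Z(E_k)|\to1$. By periodicity $h\in\Z$. Divide the segment from $s_k$ to $s_k+2\pi i$ into a fixed number of steps of length $\ell<1/10$, and let $\psi$ be the phase of $Z(E_k)$ continued along it.

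We claim that at each division point all but a fraction $o(1)$ of the mass of $E_k$ has phase within $1/10$ of $\psi$. Assume this at one point. At the next one, the HN factors of phase $>\psi+1/2$ are HN factors of the old truncation of $E_k$ above $\psi+1/10$, so their mass is negligible. The same holds below $\psi-1/2$, and $m/|Z|\to1$ gives the claim. But $E_k$ is semistable of the same phase at both ends, while $\psi$ changes by $2h+o(1)$. This is a contradiction.
\end{proof}

The following theorem is proved by shrinking domains, as in the Cauchy--Kovalevskaya theorem.

\begin{thm}\label{flow-thm}
Let $Z_{x,a}$ be central charges depending smoothly on $x\in[0,1]$ and holomorphically on $a\in\C^M$. Put $\rho=A(1+|a|)^\kappa$, where $A\ge1$ and $\kappa\ge0$. Assume that $Z$ is $(r,\rho)$-tame in $a$ at every point, and that
$$|\pa_xZ(v)|\le A(1+|a|)\rho\,J_\rho(v)\quad\text{for all }v.$$
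Then any lift over $\{0\}\times\C^M$ extends to $[0,1]\times\C^M$.
\end{thm}

\begin{proof}
By tameness, $J_\rho(v)$ changes by a bounded factor when $a$ moves by $1/\rho$. Cauchy's estimates for $\pa_xZ(v)$ then give $|\pa_xJ_\rho(v)|\le C(1+|a|)\rho J_\rho(v)$.

Suppose that we have a lift at time $x$ over a large ball $|a|<R$, and let $\rho_R$ be the value of $\rho$ on its boundary. For $|a|\le R-2/\rho_R$, Proposition \ref{interior-prop} gives $J_\rho(E)\le Cm(E)$. Hence, for these $a$, the lift extends by small deformations up to time $x+c/(R\rho_R)$, where $c>0$ is independent of $x$ and $R$. So the radius decreases at the rate $2R/c$, and at time $1$ it is still at least a fixed multiple of the initial one. It remains to let the initial radius tend to infinity.
\end{proof}

\section{Gluing constructions}\label{glue-sec}

Let $\DD=\lan\DD_1,\ldots,\DD_m\ran$, and let $\si_j\in\Stab(\DD_j)$ satisfy
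\begin{equation}\label{glue-eq}
\Hom(P_j(\phi),P_l(\psi))=0\quad\text{for } j<l\text{ and }\psi<\phi+1.
\end{equation}
By \cite[Thm.~3.6]{CP} they determine a stability condition on $\DD$. Its semistable objects of phase $\phi$ are those with all components in $P_j(\phi)$, and the mass of an object is the sum of the masses of its components. We use the word \emph{glued} only in this situation. For fixed $\si_j$, condition \eqref{glue-eq} holds after shifting the phases by rapidly increasing amounts.

\begin{lem}\label{rotate-lem}
Let $\si^0\in\Stab(\DD)$, and let $\Theta$ be a central charge such that $\Theta(E)/Z^0(E)$ lies in a real interval $[-M,M]$ for all semistable $E$. Then the path $Z^0+ix\Theta$, $0\le x\le1$, lifts. Its endpoint $\si$ satisfies $m_\si\ge m_{\si^0}$ and $d(\si,\si^0)\le(\arctan M)/\pi<1/2$.
\end{lem}

\begin{proof}
Consider the lift $\si_x$ for as long as it exists and $d(\si_x,\si^0)<1/2$. Let $E$ be $\si_x$-semistable, say of phase $0$. On its HN factors for $\si^0$ write $Z^0=r_ke^{i\alpha_k}$ and $\Theta=\theta_ke^{i\alpha_k}$, where $\pi/2>\alpha_1>\ldots>\alpha_l>-\pi/2$. In a truncation triangle $A\to E\to B$ for $\si^0$, both $A$ and $B$ lie in $P_x(-1,1)$, so $A\in P_x(-1,0]$. Hence
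$$I_j=\sum_{k\le j}(r_k\sin\alpha_k+x\theta_k\cos\alpha_k)\le0,\qquad I_l=0.$$
The cases $j=1$ and $j=l-1$ show that $|\tan\alpha_k|\le M$ for all $k$. Summation by parts gives
$$Z_x(E)=\sum_k\frac{r_k}{\cos\alpha_k}-\sum_{j<l}I_j(\tan\alpha_j-\tan\alpha_{j+1})\ge m_{\si^0}(E).$$
Thus both bounds hold for $\si_x$, and they allow the lift to be continued.
\end{proof}

\begin{prop}\label{product-prop}
Let $\AA$ be the derived category of an acyclic Euclidean quiver. For $\si\in\Stab(\DD)$ and $\tau\in\Stab(\AA)$ there is a unique $\si\boxtimes\tau\in\Stab(\DD\ot\AA)$ with central charge $Z_\si\ot Z_\tau$ and with $P_\si(\phi)\boxtimes P_\tau(\psi)\subset P(\phi+\psi)$. It depends continuously on $(\si,\tau)$.
\end{prop}

\begin{proof}
The phases of $\tau$ are not dense \cite{DHKK}. So, after a rotation, $H=P_\tau(-1/2,1/2)$ is a heart of finite length. Its simple objects $S_j$ form an exceptional collection with morphisms only in positive degrees \cite{BRT}. Write $Z_\tau(S_j)=r_j+i\theta_j$, and let $G_j\in\DD$ be the components of $G\in\DD\ot\AA$. Let $\si^0$ be glued from the stability conditions $r_j\si$ on $\DD\boxtimes S_j$. We define $\si\boxtimes\tau=(Z,P)$ by Lemma \ref{rotate-lem}, with $\Theta(G)=\sum\theta_jZ_\si(G_j)$.

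Let $E$ be $\si$-semistable, say of phase $0$, and let $F\in H$ be semistable of phase $\psi$. Consider the triangle $G\to E\boxtimes F\to Q$ with $G\in P(>\psi)$ and $Q\in P(\le\psi)$. Since $d(P,P^0)<1/2$ and $E\boxtimes F\in P^0(0)$, we get $G\in P^0(\psi-1/2,0]$ and $Q\in P^0[0,\psi+1/2)$. So $G$ is a subobject of $E\boxtimes F$ in $P^0(\psi-1/2,\psi+1/2]$. Put $\theta'_j=\Im(e^{-i\pi\psi}Z_\tau(S_j))$. We claim that
\begin{equation}\label{king-eq}
\sum_j\theta'_j\,\Re\bigl(e^{-i\pi\psi}Z_\si(G_j)\bigr)\le0.
\end{equation}
The module $F$ is King semistable for $\theta'$. Such weights form a rational polyhedral cone, so we may assume $\theta'$ rational. By \cite{King,DW} some determinantal semi-invariant does not vanish on $F$. That is, there is a natural map $\bigoplus G_j^{a_j}\to\bigoplus G_j^{b_j}$, with $a-b$ a positive multiple of $\theta'$, which is invertible for $E\boxtimes F$. It is then injective for the subobject $G$, which gives \eqref{king-eq}. Now
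$$\cos(\pi\psi)e^{-i\pi\psi}Z(G)=Z^0(G)+ie^{-i\pi\psi}\sum_j\theta'_jZ_\si(G_j)$$
has imaginary part $\le0$. As $G\in P(\psi,1/2)$, we get $G=0$. So $E\boxtimes F$ lies in $P(-1/2,\psi]$ and its central charge has phase $\psi$, i.e., it is semistable.

Any stability condition with the required property is within $\max|\phi(S_j)|<1/2$ of $\si^0$, because the objects $E\boxtimes S_j$ generate the slices of $\si^0$. For nearby pairs $(\si,\tau)$ the same bound holds up to a small error. Uniqueness and continuity follow from \eqref{coarse-eq}.
\end{proof}

Next, we drop \eqref{glue-eq} when one component is much lighter than the other. Let $\DD=\lan\AA,\BB\ran=\lan\BB,\AA'\ran$, and identify $\AA'$ with $\AA$ through $\DD/\BB$. Let $q:\DD\to\AA$ be the projection, and let $\beta^*$, $\beta^!$ be the left and right adjoints of the inclusion of $\BB$. Given $\si_\AA$ and $\si_\BB$, put
\begin{equation}\label{bbd-eq}
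P(\phi)=\{E\ |\ qE\in P_\AA(\phi),\ \beta^!E\in P_\BB(\le\phi),\ \beta^*E\in P_\BB(\ge\phi)\}.
\end{equation}

\begin{prop}\label{light-prop}
(a) $P$ is a slicing. It moves by at most $\eta$ if $P_\AA$ and $P_\BB$ do. If \eqref{glue-eq} holds for either of the two decompositions, then $P$ is the glued slicing.

\noindent
(b) Assume that $m_\BB(\beta^*A)\le\eps\,m_\AA(A)$ for all $A\in\AA$, where $\eps<1/50$. Then $P$ is $5\eps$-adapted to the central charge $Z$ extending $Z_\AA$ and $Z_\BB$.
\end{prop}

\begin{proof}
(a) By \cite[1.4.10]{BBD}, the $t$-structures $P(>\phi)$ on $\AA$ and $\BB$ glue, and so do the $t$-structures $P(\ge\phi)$. Truncate $E$ in both ways at each HN phase of $qE$. The resulting pieces lie either in some $P(\phi)$ or in $\BB$, and the HN filtrations of the latter complete that of $E$. The second assertion is clear. Under \eqref{glue-eq}, the semistable objects of both components satisfy \eqref{bbd-eq}, which gives the third.

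(b) It suffices to consider $E\in P(0)$. Put $B=\beta^*E$ and $\mu=\eps\,m_\AA(qE)$. The cone of $\beta^!E\to B$ is $\beta^*qE$, which has mass $\le\mu$. For each of the hearts $P_\BB(0,1]$ and $P_\BB(1/2,3/2]$, the cohomology objects of $B$ in degrees $\le0$ embed into those of this cone. So the HN factors $B_j$ of $B$ satisfy
$$\sum_j|\Im Z(B_j)|\le\mu,\qquad\sum_{\phi(B_j)>1/2}|\Re Z(B_j)|\le\mu.$$
Hence $|Z(B)-m_\BB(B)|\le4\mu$, and $|Z(E)-m_\AA(qE)-m_\BB(B)|\le5\mu$. This controls the phase of $Z(E)$. It also bounds the masses of $qE$ and $\beta^!E$, and hence $\dim\Hom^*(G,E)$, by $C|Z(E)|$.
\end{proof}

Let $c_1,\ldots,c_m:[0,1]\to\C$ be paths with pairwise distinct values. Call them \emph{generic} if no three imaginary parts ever coincide, and two coincide only at finitely many interior points, where they change order. Start with a decomposition $\lan\DD_1,\ldots,\DD_m\ran$ ordered by increasing $\Im c_j(0)$, and change it along the path by the following rule. When two neighbors change order, keep the one with smaller $\Re c_j$ and mutate the other through it. Mutation identifies the new components with the $\DD_j$.

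\begin{lem}\label{transport-lem}
Let $c_j$ be generic, and let $\si_j(x)$ be paths in $\Stab(\DD_j)$. Let $Z^\la(x)$, for $\la>0$, be paths of central charges on $\DD$. Assume that, for some $b_j\in\R$, the restriction of $\la^{b_j}e^{-\la c_j(x)}Z^\la(x)$ to the $j$th component at $x$ tends to $Z_j(x)$ as $\la\to\infty$, uniformly in $x$. Then for large $\la$ the path $Z^\la$ has a lift, which at both ends is glued from small deformations of $\la^{-b_j}e^{\la c_j}\si_j$.
\end{lem}

\begin{proof}
Away from the crossings, \eqref{glue-eq} holds for large $\la$. On a short interval around a crossing, the two components involved generate a fixed subcategory, and the ratio of their masses is exponentially small. Proposition \ref{light-prop} gives stability conditions on this subcategory. They are continuous in $x$ and glued at both ends of the interval, by \eqref{coarse-eq}. Up to a common shift of phases they stay within $\eta\la$ of a fixed slicing, where $\eta$ is small if the interval is short. So they can be glued to the remaining components.
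\end{proof}

The last lemma of this section passes from a family on $\DD$ to a family on a component.

\begin{lem}\label{extract-lem}
Let $\DD=\lan E_1,\ldots,E_p,\CC,E_{p+1},\ldots,E_m\ran$ with $E_j$ exceptional. Let $\si^k$ be families on $\DD$ over a convex domain $U\ni z_0$, and let $N_k\to\infty$. Assume that, on compact subsets of $U$:
\begin{enumerate}
\item $\|dZ^k\|\le N_k^C$;
\item the restrictions $Z^k|_\CC$ converge to some $Z$, and factor through a quotient $\Lambda$ as in Corollary \ref{normal-cor};
\item $\si^k(z_0)$ is glued, and its component on $\CC$ tends to $\si_0$;
\item the functions $Z^k(E_j)$ do not vanish, and their phases $\phi_j$, continued from $z_0$, satisfy $\phi_j\le-N_k/C$ for $j\le p$, $\phi_j\ge N_k/C$ for $j>p$, and $\phi_l-\phi_j\ge N_k/C$ whenever $j<l$ and $\Hom^*(E_j,E_l)\ne0$.
\end{enumerate}
Then on compact subsets $\si^k$ is glued for large $k$, and its components on $\CC$ converge to a lift of $Z$.
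\end{lem}

\begin{proof}
Replace $U$ by a relatively compact convex subdomain, and put $U_\tau=z_0+\tau(U-z_0)$. For large $k$ let $\tau\in(0,1]$ be maximal such that $\si^k$ is glued over $U_\tau$. The restrictions to $\CC$ are uniformly tame by (2). So, by (1) and Proposition \ref{interior-prop}, the family on $\CC$ satisfies
$$\|dZ^k\|\le\min\bigl(N_k^C,\ C/\operatorname{dist}(z,\pa U_\tau)\bigr).$$
Hence segments from $z_0$ in $U_\tau$ have length $O(\log N_k)$. Thus the family on $\CC$ extends slightly beyond $U_\tau$ and stays within distance $O(\log N_k)$ of $\si_0$. By (4), condition \eqref{glue-eq} still holds there, and the glued lift equals $\si^k$ by uniqueness. Therefore $\tau=1$, and Corollary \ref{normal-cor} applies.
\end{proof}

\section{Toric Fano varieties}\label{fano-sec}

Let $Y$ be a smooth toric Fano variety of dimension $n\ge2$, and write $c_1=c_1(Y)$. Let $v_1,\ldots,v_N$ be the generators of the rays of its fan, and $\Delta$ their convex hull. On $\T=(\C^*)^n$ put
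$$W_t=\sum_je^{t_j}x^{v_j},\qquad\Omega=d\log x_1\wedge\ldots\wedge d\log x_n.$$
Here $t\mapsto(t_j)$ is a linear section of the map $\C^N\to H^2(Y,\C)$ given by the toric divisors. We choose it so that $W_{t+sc_1}=e^sW_t$. The \emph{large volume limit} is the limit in which $-\Re t$ tends to infinity inside a closed subcone of the ample cone.

Let $V$ be a Laurent polynomial which is nondegenerate at infinity and has $0$ in the interior of its Newton polytope. All $W_t$ are of this kind, as the faces of $\Delta$ are simplices. Let $\FF(V)$ be the derived Fukaya--Seidel category, graded by $\Omega$, with the sign conventions of \cite{HKK}. We use the following known facts.

\begin{itemize}
\item[(F1)] The category $\FF(V)$ is locally constant in $V$, for a fixed polytope, and its Grothendieck group is $H_n(\T,\Re V\gg0)$. If $V$ is Morse, a distinguished system of thimbles is a full exceptional collection. Morphisms between them are the Floer complexes of the vanishing cycles, which can be computed in any Liouville subdomain of the fiber containing the cycles. Hurwitz moves act by mutations. For polynomials in disjoint variables, $\FF(V+V')=\FF(V)\ot\FF(V')$, compatibly with products of thimbles. See \cite{Sei,GPS}.

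\item[(F2)] There is an equivalence $\DD(Y)\simeq\FF(W_t)$ under which the class of $E$ is Iritani's cycle $\Gamma_t(E)$; see \cite{FZ} and the references there. By \cite{Ir09}, $\chi(E,E')=\pm\Gamma_{t+\pi ic_1}(E)\cdot\Gamma_t(E')$, with a sign depending only on $n$, and
\begin{equation}\label{gamma-eq}
Z_t(E):=\int_{\Gamma_t(E)}e^{-W_t}\Omega=\int_Ye^{-t}\,\widehat\Gamma_Y\operatorname{Ch}(E)\Bigl(1+\sum_{d\ne0}I_d\,e^{t\cdot d}\Bigr).
\end{equation}
Here $\operatorname{Ch}=\sum(2\pi i)^k\operatorname{ch}_k$, the sum is over effective curve classes, and $|I_d|\le C^{c_1\cdot d}/(c_1\cdot d)!$.
\end{itemize}

On $\FF(V)$ we consider the central charge $Z_V=\int e^{-V}\Omega$. Suppose that $V$ is Morse and its critical values $w_j$ have distinct imaginary parts. Let $E_j$ be a graded thimble over $w_j+\R_{\ge0}$, with grading $\alpha_j$ at the critical point. By Laplace's method, $Z_{\mu V}(E_j)$ is asymptotic to a positive multiple of $\mu^{-n/2}e^{-\mu w_j+i\pi\alpha_j}$ as $\mu\to+\infty$.

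\begin{definition}
A lift of the central charges $Z_V$ is \emph{standard at} such a $V$ if, for large $\mu$, its value at $\mu V$ is glued from the $E_j$ with phases $\alpha_j-\mu\Im w_j/\pi+o(1)$. It is \emph{standard} if this holds for all such $V$.
\end{definition}

Fix $D\ge3$. Let $\VV$ be the space of Laurent polynomials involving all the monomials $x_j^{\pm D}$ with nonzero coefficients, and otherwise only monomials $x^m$ with $|m|=\sum|m_j|<D$.

\begin{prop}\label{master-prop}
The central charges $Z_V$ have a standard lift over the universal covering of $\VV$. The norm $\|dZ_V\|$ is bounded by a polynomial in the absolute values of the coefficients of $V$ and the inverses of the leading ones.
\end{prop}

\begin{proof}
{\bf Step 1}. Let $n=1$. Then $\FF(V)$ is the derived category of an acyclic Euclidean quiver, and \cite[Thm.~5.3]{HKK} gives a lift from the flat surfaces defined by $e^{-V}\Omega$. For $\mu V$, the grading of $E_j$ in the flat structure stays within $O(1)$ of $-\mu\Im w_j/\pi$. The same is then true of its HN phases, by the formula for the degree of an intersection point. So the slicing is at bounded distance from the glued one. As the gaps between the phases tend to infinity, every semistable object is a direct sum of shifts of the $E_j$. Hence each $E_j$ is stable, i.e., is represented by a saddle connection. All but a fraction $o(1)$ of the length of the thimble lies near the critical point, so this saddle connection has the required grading.

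\noindent
{\bf Step 2}. Let $V_0$ be a general sum of polynomials in the separate variables. For $a\in\C^{2n}$ put $V^a=V+\sum_j(a_j^+x_j+a_j^-x_j^{-1})$. Proposition \ref{product-prop} gives a lift over all the $\mu V_0^a$, which is standard at $V_0$.

Derivatives of $Z_{V^a}$ in $a$ insert monomials into the integral, and $x^m$ needs $|m|$ of them. Put $r=nD+1$. If $|m|=r$, then $|m_j|>D$ for some $j$, and we write $x^m=gx_j^{\pm D}$ with the sign of $m_j$. The identity
$$\int(x_j\pa_jg-g\,x_j\pa_jV^a)e^{-V^a}\Omega=0$$
expresses the insertion of $x^m$ through insertions of $x^{m'}$ with $|m'|<r$. The parameter $a$ enters linearly, and only when $|m'|\le r-D+1$. So $Z_{V^a}$ is $(r,\rho)$-tame with $\rho=A(1+|a|)^{1/(D-1)}$, where $A$ is polynomially bounded. Differentiating along a path in $\VV$ inserts monomials with $|m|\le D$, and $\rho^D\le C(1+|a|)\rho$. By Theorem \ref{flow-thm}, every path from $V_0$ lifts. The bound on $dZ_V$ follows from Proposition \ref{interior-prop}.

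\noindent
{\bf Step 3}. The derivative of a critical value in the coefficient of $x^m$ is the value of $x^m$ at the critical point. So any three critical values vary independently, and along a general path the functions $c_j=-w_j$ are generic. By (F1) and Lemma \ref{transport-lem}, the lift is standard.
\end{proof}

\begin{thm}\label{fano-thm}
The central charges $Z_t$ have a standard lift $t\mapsto\si_t\in\Stab(Y)$ over $H^2(Y,\C)$. In the large volume limit $\|dZ_t\|=O(1/|\Re t|)$. For a line bundle $\mathcal L$, an object $E$ is semistable for $\si_{t-2\pi ic_1(\mathcal L)}$ if and only if $E\ot\mathcal L$ is semistable for $\si_t$, and the phases agree.
\end{thm}

\begin{proof}
{\bf Step 1}. We perturb $W_t$ into $\VV$. Choose a basis $(e_j)$ of the lattice in general position: the generators of any cone of the fan, together with any basis vectors, should be independent if there are at most $n$ vectors in all. This is possible since $\operatorname{SL}_n(\Z)$ is Zariski dense in $\operatorname{SL}_n$. Take $D>\max|v_j|$. Fix $t_0$, and a small ball $B$ around it in an affine hyperplane transversal to $c_1$. Let $U$ consist of the points $t+sc_1$ with $t\in B$, $\Re s>-1$ and $|\Im s|$ small. Over $U$ consider
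$$V_\de=e^s\Bigl(W_t+\sum_{m=\pm De_j}\de^{h_m}x^m\Bigr),$$
where the $h_m$ are general positive integers, and $\de\to0$ along a general ray.

The heights $h_m$, together with height $0$ at the $v_j$, subdivide the Newton polytope into $\Delta$ and simplices $S$. For each $S$, a rescaling of $x$ by powers of $\de$ turns $V_\de$ into $\de^{-a_S}(f_S+o(1))$. Here $a_S>0$, and $f_S=\sum\gamma_jx^{m_j}$ is supported on the vertices of $S$. By general position, the barycentric coordinates $b_j$ of $0$ with respect to $S$ are all nonzero. The critical points of $f_S$ are the solutions of $\gamma_jx^{m_j}=b_jw$, where $w\ne0$ is the critical value. They are nondegenerate, and their number is the normalized volume of $S$. By Kouchnirenko's theorem \cite{Kou}, the critical points of $V_\de$ are therefore of two kinds. The \emph{near} ones converge to critical points of $e^sW_t$. The \emph{far} ones have critical values $\de^{-a_S}(w+o(1))$.

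\noindent
{\bf Step 2}. Group the far critical points by the leading terms of their values at $t_0$. Within a group the vanishing cycles are disjoint, so the thimbles are mutually orthogonal. Put $N=|\de|^{-\min a_S}$. If $U$ is thin enough, the imaginary parts of the far critical values are at least $N/C$ in absolute value, and differ by at least $N/C$ between groups. The near vanishing cycles lie in a Liouville subdomain which is a deformation of the fiber of $W_t$. By (F1), the near thimbles generate a component $\CC\simeq\FF(W_t)\simeq\DD(Y)$, and we have a decomposition as in Lemma \ref{extract-lem}, independent of $\de$.

A thimble integral is the Laplace transform of the period of a vanishing cycle. By regularity of the Gauss--Manin connection, this period grows at most polynomially in $1/|\de|$ and in the value of $V_\de$. So only the part of a thimble where $V_\de$ is within $|\de|^{-\eps}$ of the critical value contributes asymptotically, for any small $\eps>0$. For far thimbles this part lies in a Morse chart of $f_S$. For near cycles it can be chosen inside the region $|x_j^{\pm1}|\le|\de|^{-C\eps}$, where the perturbation tends to $0$. Thus $Z_{V_\de}|_\CC\to Z_{t+sc_1}$, and Laplace's asymptotics are uniform in $\de$.

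\noindent
{\bf Step 3}. Take a ray in $U$ in the direction $c_1$ on which $W$ is Morse with distinct imaginary parts of the critical values. Beyond some point $z_0$ of the ray, independent of $\de$, the thimbles of $V_\de$ with their asymptotic phases satisfy \eqref{glue-eq}. The resulting glued lift agrees at infinity with that of Proposition \ref{master-prop}. (Ties between orthogonal thimbles can be removed by perturbing $V_\de$.) So the two agree at $z_0$.

All the hypotheses of Lemma \ref{extract-lem} now hold, with $\Lambda=K(Y)\ot\C$. We get a lift of $Z$ over $U$. It does not depend on the ray, so it is standard. Standard lifts agree on the overlaps of the sets $U$, and give the family $\si_t$.

\noindent
{\bf Step 4}. Let $\Im t$ be bounded. By \eqref{gamma-eq}, near the large volume limit $Z_t(v)$ is a polynomial of degree $\le n$ in $t$, plus an exponentially small term. The polynomial determines $v$, because $H^*(Y)$ is generated by divisors. Hence $Z$ is $(n+1,C/|t|)$-tame, and Proposition \ref{interior-prop} gives $\|dZ_t\|=O(1/|t|)$. It also shows that the constant in the support property grows at most polynomially in $|t|$.

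Translation by $-2\pi ic_1(\mathcal L)$ gives a loop of Laurent polynomials, up to the action of $\T$. Its monodromy is an autoequivalence $\Phi$ of $\DD(Y)$, which relates the two stability conditions since the standard lift is unique. By \eqref{gamma-eq}, $\Phi$ acts on $K(Y)$ as $\ot\mathcal L$. By \cite{BO}, $\Phi=g^*(-)\ot\mathcal L[2k]$, where $g\in\Aut Y$ acts trivially on cohomology. Such a $g$ lies in the identity component \cite{Cox}, so it fixes exceptional objects, and hence the family. Finally $k=0$, because at large volume the two stability conditions are at distance $<1$, and $\ot\mathcal L$ fixes skyscraper sheaves. This proves the last assertion, which removes the restriction on $\Im t$.
\end{proof}

Call $t$ \emph{general} if $W_t$ is Morse with distinct nonzero critical values. The other $t$ form a proper analytic subset, since the gradient of a critical value in the $t_j$ is nonzero and determines the critical point.

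\begin{cor}\label{line-cor}
Fix a general $t$, and write $\si_s$, $Z_s$ for $\si_{t+sc_1}$, $Z_{t+sc_1}$. As functions of $\mu=e^s$, the $Z_s(v)$ satisfy a monic linear differential equation with rational coefficients, bounded at infinity. Moreover $\|\pa_sZ_s\|\le\nu(|\mu|)$ for an increasing function $\nu$ with $\nu(0+)=0$ and $\nu(x)\le C(1+x)$.
\end{cor}

\begin{proof}
The span of these functions is invariant under monodromy and has moderate growth at $0$. In sectors at infinity it has bases asymptotic to $\mu^{-n/2}e^{-\mu w_j}$. The Wronskian construction gives the equation. The estimate follows from Proposition \ref{interior-prop} for large $\mu$, and from Theorem \ref{fano-thm} for bounded $\mu$.
\end{proof}

\section{The square root stack}\label{root-sec}

Let $\iota:X\to Y$ be a smooth anticanonical divisor. If $\si\in\Stab(Y)$ is within distance $1$ of its twist by $\OO(X)$, then it \emph{restricts} to $X$: there is a stability condition $\si|_X$ with central charge $Z\circ\iota_*$ and slices $\{F\ |\ \iota_*F\in P(\phi)\}$. This is \cite[Cor.~2.2.2]{Pol}, as used in \cite{Li}, and it holds for any smooth divisor. The mass-Hom bound is inherited by adjunction.

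Let $p:\YY\to Y$ be the square root stack along $X$, with tautological line bundle $L$, so that $L^2=p^*\OO(X)$. If $Y$ has a double covering branched along $X$, then $\DD(\YY)$ is the equivariant category studied in \cite{CP}. For $E\in\DD(\YY)$ put $E^0=p_*E$ and $E^1=p_*(E\ot L)$. Let $j_0:\DD(X)\to\DD(\YY)$ be pull-back to the stacky divisor followed by push-forward, and let $j_1=j_0\ot L^{-1}$. The pair $(E^0,E^1)$ equals $(A,A)$ for $p^*A$, equals $(\iota_*F,0)$ for $j_0F$, and equals $(0,\iota_*F)$ for $j_1F$. By \cite[Thm.~5.1]{CP} and \cite{IU},
\begin{equation}\label{sod-eq}
\DD(\YY)=\lan p^*\DD(Y),j_0\DD(X)\ran=\lan j_1\DD(X),p^*\DD(Y)\ran.
\end{equation}
There are exact triangles $j_1F\to p^*\iota_*F\to j_0F$. The adjoints of $j_0$ satisfy
\begin{equation}\label{adjoint-eq}
\iota_*j_0^!E=\Cone(E^0\to E^1)[-1],\qquad\iota_*j_0^*E=\Cone(E^1(-X)\to E^0).
\end{equation}

Fix a general $t$, write $W=W_t$ and $\Gamma_s=\Gamma_{t+sc_1}$, and keep the notation of Corollary \ref{line-cor}. For $(\log\la,u)\in\C^2$ put $\psi=\sqrt\la\,u$ and $s(y)=\log(2\sqrt\la\,y)$, and define
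\begin{equation}\label{heat-eq}
Z_{\la,u}(E)=\frac1{\sqrt\pi}\int_0^\infty e^{-y^2}\Bigl(e^{-2i\psi y}Z_{s(y)-\frac{\pi i}2}(E^0)+e^{2i\psi y}Z_{s(y)+\frac{\pi i}2}(E^1)\Bigr)dy.
\end{equation}
This is an entire function. Since $Z_{s+2\pi i}(A)=Z_s(A(-X))$, we have
\begin{equation}\label{sym-eq}
Z_{e^{2\pi i}\la,u}(E)=Z_{\la,u}(E\ot L^{-1}).
\end{equation}
Writing a Gaussian as a Fourier integral for $k=0$, and then using \eqref{sym-eq}, we get
\begin{equation}\label{gauss-eq}
Z_{\la,u}(p^*A\ot L^k)=\int_{\Gamma_s(A)}e^{-\la(W-u)^2}\Omega,\qquad s=\log\sqrt\la-k\pi i.
\end{equation}

\begin{prop}\label{initial-prop}
For a sufficiently small $\la=\la_0>0$, the central charges $Z_{\la,u}$ lift over the whole $u$-plane.
\end{prop}

\begin{proof}
We lift $e^{\psi^2}Z_{\la,u}$, starting with the half-plane $\Re\psi\le0$. Put
$$a(\psi)=\frac1{\sqrt\pi}\int_0^\infty e^{-(y+i\psi)^2}dy=\frac12+\frac1{\sqrt\pi}\int_0^{-i\psi}e^{-z^2}dz,\qquad b=1-a.$$
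This is the function of \cite[Prop.~7.5]{CP}, where its Riemann surface is described. It maps the imaginary axis onto $(0,1)$. The open half-plane $\Re\psi<0$ is the union of two domains $U_0$ and $U_1$. The function $\log a$ maps $U_0$ isomorphically onto the upper half-plane, and $\log b$ maps $U_1$ onto the lower one. Their intersection is the domain $0<\phi(a)<1$, which is adjacent to the imaginary axis.

\noindent
{\bf Step 1}. Let $\si=(Z,P)\in\Stab(Y)$ be within a small distance $\eps$ of its twist by $\OO(X)$. We claim that the model charges
$$Z^{\mathrm{mod}}_\psi(E)=aZ(E^0)+bZ(E^1)$$
lift over $\Re\psi\le0$. Moreover, on compact sets the masses are at least $(m_\si(E^0)+m_\si(E^1))/C$, with $C$ independent of $\si$.

Over $U_0$ use the first decomposition \eqref{sod-eq}. As $\Hom(p^*A,j_0F)=\Hom(A,\iota_*F)$, we can glue $\si$ and $a\si|_X$ when $\phi(a)\ge1$. When $0<\phi(a)<1$, put $\theta=\pi(1-\phi(a))/2$. Glue $\cos\theta\,e^{-i\theta}\si$ and $\cos\theta\,e^{i\theta}a\si|_X$, and apply Lemma \ref{rotate-lem}, with $\Theta/Z^0=\pm\tan\theta$ on the two components. This gives a lift over $U_0$ with the required bound. It is continuous by \eqref{coarse-eq}. The second decomposition gives a lift over $U_1$ in the same way.

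Let $Q$ be the slicing \eqref{bbd-eq} obtained from $\si$ on $\AA=p^*\DD(Y)$ and $\si|_X$ on $\BB=j_0\DD(X)$. By \eqref{adjoint-eq}, for $E\in Q(\phi)$ we have $E^1\in P(\phi)$ and $E^0\in P[\phi-\eps,\phi]$. So $Q$ is adapted to $Z^{\mathrm{mod}}$ on the neighborhood $U_*$ of the imaginary axis where $\phi(a)$ and $\phi(b)$ are small. This gives a lift over $U_*$, again with the required bound. Conversely, \eqref{adjoint-eq} shows:
\begin{itemize}
\item[$(*)$] if $E^0,E^1\in P[\phi-\eta,\phi+\eta]$ for all $\phi$ and all $E\in Q'(\phi)$, then $d(Q',Q)\le\eta+\eps$.
\end{itemize}
The overlaps of $U_0$, $U_1$, $U_*$ are connected, so it is enough to compare the lifts at single points. For very small $|a|$, Proposition \ref{light-prop} lifts the path on which $\phi(a)$ goes from $2$ to $0$. This lift starts at the glued stability condition and ends near $Q$. So the lifts over $U_0$ and $U_*$ agree. The same argument with small $|b|$ and $\BB=j_1\DD(X)$, together with $(*)$, compares $U_1$ and $U_*$. As the triple overlap is nonempty, the claim follows.

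\noindent
{\bf Step 2}. By \eqref{length-eq}, $\|Z_{s'}-Z_s\|_{\si_s}\le\exp\bigl(\int_s^{s'}\nu(|e^z|)\,|dz|\bigr)-1$. Inserting this into \eqref{heat-eq} and using dominated convergence, we get three estimates as $\la\to0$.

(i) For bounded $\psi$, and $\si=\si_{\log\sqrt\la}$ in Step 1, the difference between $e^{\psi^2}Z_{\la,u}(E)$ and $Z^{\mathrm{mod}}_\psi(E)$ is $o(m_\si(E^0)+m_\si(E^1))$.

(ii) For $|\psi|\ge1$ and $\Re\psi\le0$, the restriction of $e^{\psi^2}Z_{\la,u}$ to $p^*\DD(Y)$ is uniformly within $o(1)$ of $Z_{s_1}$, in the norm of $\si_{s_1}$, where $s_1=\log(-2\sqrt\la\,\psi)$. Indeed, after shifting the contour this restriction becomes
$$\frac1{\sqrt\pi}\int_\R e^{-y^2}Z_{\log(2\sqrt\la(iy-\psi))}\,dy,$$
and $\nu(3\sqrt\la|\psi|)/|\psi|\to0$ uniformly.

(iii) For $|\psi|$ large and $-\pi/8\le\arg(-\psi)\le\pi/2$, the restriction to $j_0\DD(X)$ is uniformly within $o(1)$ of the central charge of $a\si_{s_2}|_X$, in the norm of the latter, where $s_2=\log(\sqrt\la/|\psi|)$. To see this, rotate the ray of integration by $\pi/5$, rescale $y$ by $|\psi|$, and use $a\sim e^{\psi^2}/(2\sqrt\pi\,i\psi)$. The same holds for $j_1$ and $b$ in the conjugate sector.

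\noindent
{\bf Step 3}. We construct a lift for $|\psi|\ge K$, with $K$ independent of $\la$. Equip the components with the small deformations given by (ii) and (iii). The stability conditions $\si_{s_1}$, $\si_{s_2}$ and their twists by $\OO(\pm X)$ are joined by paths of length $O(|\psi|)$, uniformly in $\la$. On the other hand, $\log a$ and $\log b$ are $\psi^2+O(\log|\psi|)$ in their sectors.

For $\pi/8\le\arg(-\psi)\le3\pi/8$ we have $\Im\psi^2\ge|\psi|^2/2$, so we can glue along the first decomposition \eqref{sod-eq}. For $3\pi/8\le\arg(-\psi)\le\pi/2$ we have $\Re\psi^2\le-|\psi|^2/2$. Then Proposition \ref{light-prop} applies to $\BB=j_0\DD(X)$, since $\beta^*p^*A=j_0\iota^*A$. The conjugate sectors are treated in the same way, using $j_1$. For $|\arg(-\psi)|\le\pi/8$ we have $\Re\psi^2\ge|\psi|^2/2$. Then Proposition \ref{light-prop} applies to $\BB=p^*\DD(Y)$, since $\beta^*j_1F=p^*\iota_*F$. On the rays separating the sectors, both constructions give the glued stability condition, by Proposition \ref{light-prop}(a) and \eqref{coarse-eq}.

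\noindent
{\bf Step 4}. For small $\la$, Step 1 and (i) give a lift over the half-disc $|\psi|\le K+1$. On the ray $\arg(-\psi)=\pi/4$ it is close to the lift of Step 3. So the two agree, and we have a lift over $\Re\psi\le0$.

The same construction works for $e^{2\pi i}\la$, and by \eqref{sym-eq} gives a lift over $\Re\psi\ge0$. By $(*)$, at $\psi=0$ both lifts are close to $Q$. Hence they agree along the imaginary axis.
\end{proof}

\begin{thm}\label{root-thm}
This lift extends to a family $\si_{\la,u}$ over all $(\log\la,u)\in\C^2$. For bounded $u$ and large $|\la|$ one has $\|\pa_uZ_{\la,u}\|\le|\la|^C$.
\end{thm}

\begin{proof}
The function $\sqrt\la\,Z_{\la,u}(E)$ is a linear combination of integrals
$$I=\int e^{\mu^2/4\la+\mu u}\,Z_{\log\mu}(A)\,d\mu$$
over rays from $0$. They satisfy the heat equation $\pa_\la I=-\pa_u^2I/4\la^2$.

Clear denominators in the equation of Corollary \ref{line-cor}, and multiply it by a high power of $\mu$, so that integration by parts produces no boundary terms. The resulting operator is $\mu^d\pa_\mu^k$ plus terms of lower total degree. Replacing $\mu$ by $\pa_u$, and $\pa_\mu$ by $-u-\pa_u/2\la$, gives an operator of order $r=d+k$ annihilating $I$. After making it monic, the coefficient of $\pa_u^j$ is a polynomial in $\la^{\pm1}$ and $u$, of degree $\le r-j$ in $u$. So $Z_{\la,u}$ is $(r,A(1+|u|))$-tame in $u$, with $A$ polynomially bounded in $|\la|^{\pm1}$. Theorem \ref{flow-thm}, with $\kappa=1$, applies along any path in $\log\la$. Proposition \ref{interior-prop} gives the estimate.
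\end{proof}

\section{Calabi--Yau hypersurfaces}\label{cy-sec}

For $A\in K(Y)$ and $u\gg0$, the cycle $\Gamma_t(A)$ cuts out a compact cycle in the fiber $W_t=u$. Let $\Pi(A;u)$ be the integral of $\Omega/dW_t$ over this cycle. It continues analytically in $u$ to the complement of the critical values $w_j$.

Apply \eqref{gauss-eq} to $[j_0\iota^*A]=[p^*A]-[p^*A\ot L^{-1}]$, with $\la>0$. The corresponding cycle lies over a horizontal line passing below all the $w_j$. So for $\Im u\ll0$
\begin{equation}\label{line-eq}
Z_{\la,u}(j_0\iota^*A)=\int_{u+\R}e^{-\la(y-u)^2}\,\Pi(A;y)\,dy.
\end{equation}
Letting $\la\to\infty$ here and in \eqref{heat-eq}, we get, for $F=\iota^*A$,
\begin{equation}\label{laplace-eq}
\Pi(A;u)=\frac1{2\pi}\int_0^\infty e^{-ixu}\,Z_{\log x-\frac{\pi i}2}(\iota_*F)\,dx.
\end{equation}
By the hard Lefschetz theorem, $\NN(X)_\Q=\iota^*K(Y)_\Q\oplus\ker\iota_*$. So $\Pi$ defines a multivalued family of central charges $\Pi_u$ on $X$, vanishing on $\ker\iota_*$. By \eqref{laplace-eq}, for general $t$ no other class is killed by $\Pi_u$ for all $u$.

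Let $\widetilde\MM\subset H^2(Y,\C)$ be the set of $t$ for which $1$ is not a critical value of $W_t$, so that $\MM=\widetilde\MM/2\pi iH^2(Y,\Z)$. Let $Z^X_t$ be $\Pi_1$, continued from the large volume limit. By homogeneity,
$$Z^X_{t-c_1\log u}=u\,\Pi_u.$$
These are the periods of Batyrev's mirror family. By \cite{Ir11} they are, up to normalization, the central charges given by the quantum cohomology and the Gamma class of $X$.

\begin{thm}\label{main-thm}
Let $X$ be a smooth anticanonical divisor in a smooth toric Fano variety $Y$ of dimension $n\ge2$. Then $Z^X$ lifts to a holomorphic map $\si^X$ from the universal covering of $\MM$ to $\Stab(X)$, with the following properties.
\begin{enumerate}
\item Near the large volume limit all skyscraper sheaves are stable of the same phase.
\item For every deck transformation $\gamma$ there is an autoequivalence $\Phi_\gamma$ of $\DD(X)$ such that $\si^X\circ\gamma=\Phi_\gamma\circ\si^X$.
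\end{enumerate}
\end{thm}

\begin{proof}
{\bf Step 1}. We start near the large volume limit. By \eqref{laplace-eq},
$$Z^X_t(F)=\frac1{2\pi i}\int_0^\infty e^{-x}Z_{t+(\log x-\pi i)c_1}(\iota_*F)\,dx.$$
By Theorem \ref{fano-thm}, $\si_t$ restricts to $X$, and this integral is within $o(1)$ of the central charge of $(2\pi i)^{-1}\si_t|_X$. Indeed, for $x\le e^{\eps|\Re t|}$ we can use the bound on $dZ_t$. The rest of the integral is negligible by \eqref{gamma-eq}, since the constant in the support property grows polynomially. Let $\si^X_t$ be the small deformation. Translations by $2\pi iH^2(Y,\Z)$ act on it through line bundles.

Twisting by the very ample bundle $H=\OO(X)|_X$ moves $\si^X_t$ by $o(1)$. Let $A$ be a stable subobject of the first HN factor of $\OO_x$, of phase $\phi$, and let $B\in P(\le\phi)$ be the cone of $A\to\OO_x$. For a section of $H$ vanishing at $x$, the map $A\ot H^{-1}\to A$ factors through $B[-1]$, so it is zero by comparing phases. Thus $A$ is a stable object supported at $x$, hence a shift of $\OO_x$. So $\OO_x$ is stable. Any two points lie on a smooth complete intersection curve of positive genus and bounded degree. We can restrict $\si^X_t$ to it, and there all points have the same phase \cite{Mac}. This proves (1).

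\noindent
{\bf Step 2}. Fix a general $t$, and consider the family of Theorem \ref{root-thm}. Take $u_0$ of large absolute value, with a general argument close to $-3\pi/4$. Let $E_1,\ldots,E_m\in\DD(Y)$ be the thimbles of $-u_0W$. We claim that $\si_{\la,u_0}$ is glued along
\begin{equation}\label{start-eq}
\DD(\YY)=\lan p^*E_1,\ldots,p^*E_m,j_0\DD(X)\ran
\end{equation}
for all real $\la\ge\la_0$.

For $\la=\la_0$ this follows from Step 3 of Proposition \ref{initial-prop}, because the family on $Y$ is standard. As $|u_0|\to\infty$ we have two estimates, uniform in $\la\ge\la_0$. First, by \eqref{gauss-eq}, $Z_{\la,u_0}(p^*E_j)$ is asymptotic to a nonzero constant times
\begin{equation}\label{thimble-eq}
(\la(w_j-u))^{-n/2}e^{-\la(w_j-u)^2},
\end{equation}
with $u=u_0$. Second, as in (iii) above, the restriction of $2i\sqrt{\pi\la}\,u_0Z_{\la,u_0}$ to $j_0\DD(X)$ is the central charge of a small deformation of $\si_{-\log|u_0|}|_X$. So \eqref{glue-eq} holds for all $\la\ge\la_0$, and the claim follows from uniqueness of lifts.

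By \eqref{line-eq}, the component of $\sqrt{\la/\pi}\,\si_{\la,u_0}$ on $\DD(X)$ converges as $\la\to\infty$. The limit is the lift of $\Pi_{u_0}$ given by Step 1.

\noindent
{\bf Step 3}. Consider a path $(\theta,u)$ starting at $(0,u_0)$, where $\theta=\arg\la$. Let $u$ avoid the points $w_j$ and the midpoints $(w_j+w_k)/2$. Attach the exponent $c_j=-e^{i\theta}(w_j-u)^2$ to $p^*E_j$, and the exponent $0$ to $j_0\DD(X)$. These are pairwise distinct. For any three of them the ratio of two differences is a nonconstant function of $u$, so after a small perturbation of the path they are generic. Mutate \eqref{start-eq} along the path as in Lemma \ref{transport-lem}. We claim that, as $|\la|\to\infty$, the central charge of the $j$th exceptional object keeps the asymptotics \eqref{thimble-eq}, while on the component $\DD(X)$
\begin{equation}\label{fiber-eq}
\sqrt{\la/\pi}\,Z_{\la,u}\to\Pi_u.
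\end{equation}

To prove this, let $\mathsf H\subset H_n(\T,\Re\la(W-u)^2\gg0;\Q)$ be the span of the cycles in \eqref{gauss-eq}. Pair two cycles by transporting the first along $\la\mapsto e^{\pi i}\la$ and intersecting it with the second, with the sign of (F2). For the cycles attached to $p^*A\ot L^k$ and $p^*B\ot L^l$, this is the intersection of $\Gamma_{s+i\alpha}(A)$ with $\Gamma_s(B)$, where $\alpha=(l-k+1/2)\pi$. If $l-k$ is $0$ or $1$, then $0<\alpha<2\pi$. So by (F2) the pairing is $\chi(A,B)$, which is the Euler pairing of the two objects. The other cases reduce to these by absorbing $L^2$ into $A$.

The classes $p^*A\ot L^k$ span an orthogonal complement to $j_0(\ker\iota_*)$ in $\NN(\YY)_\Q$, and the Euler form on this complement is nondegenerate. So we obtain a linear map from $\mathsf H$ onto this complement, which preserves the pairings and the central charges. Mutations do not affect $j_0(\ker\iota_*)$, and all our central charges vanish on it.

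For general $(\theta,u)$ the space $\mathsf H$ is spanned by steepest descent cycles for $\la(W-u)^2$. These are the thimbles at the $w_j$, and the cycles swept out by the vanishing homology over the line $u+\la^{-1/2}\R$. They form a semiorthogonal system, ordered by the imaginary parts of the exponents. At $(0,u_0)$ this system corresponds to \eqref{start-eq}. At a crossing, the cycles with smaller $\Re c$ do not change, and the others change by adding some of the former. Semiorthogonality then forces this change to be the numerical mutation. So the correspondence persists along the path, and the claim follows by Laplace's method.

\noindent
{\bf Step 4}. We show that $\Pi_u$ lifts along every path from $u_0$ avoiding the $w_j$ and the midpoints. Suppose that it lifts up to, but not including, a point $u_1$. Choose $\theta_1$ and a disc $U$ around $u_1$ such that the exponents have distinct imaginary parts on its closure. Let $z_0\in U$ be a point of the path shortly before $u_1$.

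Join $(0,u_0)$ to $(\theta_1,z_0)$ by a path as in Step 3, with $u$ staying close to the part already lifted. By Steps 2 and 3 and Lemma \ref{transport-lem}, the stability condition $\sqrt{\la/\pi}\,\si_{\la,z_0}$ is glued for $\arg\la=\theta_1$ and $|\la|\gg0$. Its component on $\DD(X)$ converges to the given lift at $z_0$. Now apply Lemma \ref{extract-lem} over $U$, with $N=|\la|$. Condition (1) is Theorem \ref{root-thm}. Condition (2) is \eqref{fiber-eq}, with $\Lambda=\NN(X)_\C/\ker\iota_*$. Condition (4) follows from \eqref{thimble-eq}. So the lift extends over $U$, and in particular past $u_1$.

\noindent
{\bf Step 5}. Consider a closed path as in Step 3. The family $\si_{\la,u}$ is single-valued, so for large $|\la|$ the same stability condition is glued along the initial and the final decompositions. The gaps between the components are large, so each stable object lies in one of them. Since $\DD(X)$ has no exceptional objects, in both decompositions the component $\DD(X)$ is generated by the stable objects that are not exceptional. Hence the composition of the mutations is an autoequivalence of $\DD(X)$. It carries the lift of $\Pi$ to its continuation along the path.

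On a small loop around a midpoint, with general $\theta$, the component $\DD(X)$ is never mutated. So the lift is single-valued there, and extends over the midpoint by Proposition \ref{removable-prop}. Thus $\Pi$ lifts over the universal covering of $\C\setminus\{w_j\}$, and any two branches differ by an autoequivalence. This autoequivalence acts on $\Lambda$ by the monodromy of the periods.

\noindent
{\bf Step 6}. Let $\widetilde\MM^\circ\subset\widetilde\MM$ be the set of general $t$. It is a locally trivial fibration whose fibers are punctured lines in the direction $c_1$. By Step 5, the family of Step 1 continues along every path in a fiber. These continuations depend continuously on the fiber, since a path close to a liftable one has a nearby lift. So $Z^X$ lifts along every path in $\widetilde\MM^\circ$, and any two branches differ by an autoequivalence.

Let $t\in\widetilde\MM\setminus\widetilde\MM^\circ$. Choose a small holomorphic disc centered at $t$, all of whose other points are general. Translating it by a path of multiples of $c_1$, we can move it inside $\widetilde\MM$ to the large volume region, keeping the punctured disc in $\widetilde\MM^\circ$. By Step 1, some branch is therefore single-valued on the punctured disc. It extends to $t$ by Proposition \ref{removable-prop}, and then to a ball around $t$. The general points of the ball form a connected set, so this extension is a branch on all of them. The other branches are its images under autoequivalences, so they extend over the same ball.

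Thus the branches form a covering space of $\widetilde\MM$, which gives $\si^X$. Property (2) holds for loops in $\widetilde\MM$ by the above, and for translations by Step 1.
\end{proof}

\begin{remark}
All the stability conditions $\si^X$ satisfy the mass-Hom bound. So they have the support property on the full numerical Grothendieck group, and by \cite{HLR} their semistable objects have proper good moduli spaces. Step 5 also covers the point $u=0$, which lies at infinity in $\MM$. For $Y=\P^n$ this is the Gepner point of the mirror family.
\end{remark}

\end{document}
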